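# Limit Law of the Energy Gap for Random Quantum One-Dimensional Systems

Claude

*Autonomous unpublished manuscript*

*The Spin-1/2 Antiferromagnetic Heisenberg Chain at Any Strength of Disorder*

**Abstract.** The energy gap $\Delta$ of the random spin-1/2 antiferromagnetic Heisenberg chain is studied for any distribution of couplings bounded away from zero and infinity. It is proved that $\ln(1/\Delta)/\sqrt N$ converges in distribution to a constant $\sigma$ times the Fisher–Young variable. In particular, the gap is never parametrically smaller on the logarithmic scale than the renormalization group predicts. The positivity of $\sigma$ is not proved, but the only alternative is shown to be $\ln(1/\Delta)=N^{o(1)}$. The proof combines the loop representation with the Lee–Yang theorem and needs no small parameter.

## 1. Introduction

Randomness changes the low energy physics of quantum spin chains profoundly. For the antiferromagnetic Heisenberg chain, the decimation method of Ma, Dasgupta and Hu [1], as analyzed by Fisher [2], predicts that the logarithm of the gap scales as $\sqrt N$. Hida [3] adapted the density matrix renormalization group to random chains and tested this prediction for couplings 1 and 1/2 with $N\le48$. He found a single scaling variable and a Gaussian tail, and left open whether the scaling function depends on the proportion of the two couplings. Fisher and Young [4] later computed the scaling function for the random transverse Ising chain. A description in terms of random walks was developed by Iglói, Juhász and Rieger [5].

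These analytical results rest either on free fermions or on a flow to strong disorder. For couplings such as Hida's, decimation has no small parameter. Weak disorder is perturbatively relevant [6], but the fixed point to which it leads has been disputed [7,8]. For such couplings we know of no rigorous lower bound on the gap of the predicted order. The recent gap bounds derived from the Lee–Yang theorem [9] require an external field.

We consider the open chain

$$H=\sum_{i=1}^{N-1}2J_i\,\mathbf S_i\cdot\mathbf S_{i+1},\qquad N\ \text{even},$$

where the $J_i$ are independent and identically distributed in a compact subinterval of $(0,\infty)$. Let $\Delta$ be the singlet–triplet gap and put $G_N=\ln(1/\Delta)$. For a standard Brownian motion $W$, let

$$D=\max_{0\le u\le v\le1}(W_v-W_u).$$

By Lévy's identity, $D$ has the law of $\max_{[0,1]}|W|$. Up to scale, this is the distribution found in [4].

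**Theorem.** *There is a constant $\sigma\in[0,\infty)$, depending only on the distribution of the couplings, such that*

$$G_N/\sqrt N\ \longrightarrow\ \sigma D\quad\text{in distribution.}$$

*If $\sigma=0$, then $P(G_N>N^\varepsilon)\to0$ for every $\varepsilon>0$.*

Thus $G_N=O(\sqrt N)$ in probability at every strength of disorder, and any power-law growth of $G_N$ forces the exponent $1/2$ and the Fisher–Young law. The uniform chain has $\sigma=0$. We expect $\sigma>0$ for every nonconstant distribution, but **we do not prove this**.

## 2. Crossing Method for the Random Chain

The argument proceeds as follows.

1. Use the Lee–Yang theorem to compare boundary conditions in the loop representation.
2. Deduce that few loops are long-lived, and that the model mixes in imaginary time.
3. Show that one ratio of crossing probabilities has a simple dependence on the time scale and determines the gap.
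4. Write its logarithm as a sum of local random terms of mean zero.

Steps 1–3 concern a fixed sample, and step 4 is taken in §3. Throughout, $N$ is large and all subchains have even length at most $N$. The constants $c,C>0$ may change from line to line. We rescale the energy so that $J_i\le1/2$.

### 2.1 Loop representation

We use the representation of Aizenman and Nachtergaele [10,11]. Draw a vertical time line at each site, and place links on bond $i$ with Poisson intensity $J_i$. A link cuts the two adjacent lines and joins them horizontally, just above and just below it. Each resulting loop has weight 2. A boundary condition for a slab of finite height is a noncrossing pairing of the line ends at the bottom, and another at the top. The measure on the infinite strip is denoted by $\phi$.

Colour the column to the right of an odd site black, and that to the right of an even site white. A link cuts its own column and joins the two neighbouring columns, so the loops separate black from white. The two outer columns of a subchain, its *walls*, have the same colour. A boundary is *wired in a colour* if it joins all columns of that colour.

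This is the continuum random-cluster model with $q=4$. We use its invariance under time translation and reflection, and the following standard facts.

- **(F1)** The FKG inequality and the domain Markov property hold. Events favoured by a colour are most likely when the boundary is wired in that colour. Joining two boundary pieces changes probabilities by a bounded factor.
- **(F2)** The conditional intensity of links lies between $J_i/2$ and $2J_i$. Hence a horizontal crossing of length $\ell$ in unit time has probability at least $e^{-C\ell}$. A horizontal crossing can also be prolonged by one site at bounded cost, as one sees by revealing all links except those on the last two bonds.
- **(F3)** A rectangle is crossed horizontally by one colour exactly when it is not crossed vertically by the other.
- **(F4)** Under $\phi$, the points $(i,0)$ and $(j,t)$ lie on the same loop with probability $4|\langle S_i^z(0)S_j^z(t)\rangle|$.

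An *interface* of a slab is an arc of a loop joining its bottom to its top. Let $\mathcal N_t$ be the number of interfaces in a slab of height $t$.

Interfaces can be revealed one at a time from either side. Suppose that two revealed interfaces have the same colour on their inner sides, and paint everything outside them in that colour. By (F1), a crossing of that colour is then, up to a bounded factor, at least as likely as under the least favourable boundary condition.

### 2.2 Comparison of boundary conditions

Mark some points $p$ with variables $u_p$, and give each loop the weight

$$\prod_p(1+u_p)+\prod_p(1-u_p),$$

where the products run over its marks. The Lee–Yang theorem of Asano and of Suzuki and Fisher [12] states that the partition function has no zeros when all $\operatorname{Re}u_p>0$. This holds however the loose ends are paired.

We recall the reason (see also [13]). Regard each line as empty or occupied. A piece of line has generating polynomial $1+xy$, and a Trotter step on a bond has

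$$(1+x_1x_2)(1+x_3x_4)+\lambda(1+x_1x_4)(1+x_2x_3),\qquad\lambda\ge0.$$

These polynomials have no zeros in the right half-plane. That property survives contraction of indices and nonzero limits.

**Lemma 1.** *Consider such a network with $L$ loose ends and a further point $x$. Let $p_\alpha$ be the probability that the loop through $x$ meets a loose end when the ends are paired by $\alpha$. Then $p_\alpha\ge cL^{-3}p_{\alpha'}$ for any two pairings.*

*Proof.* Mark all loose ends with the same variable $u$. If $k$ is the number of these marks on the loop through $x$, then

$$\mu_\alpha(u):=\partial_{u_x}\ln Z\big|_{u_x=0}=\Big\langle\frac{(1+u)^k-(1-u)^k}{(1+u)^k+(1-u)^k}\Big\rangle_u .$$

By the Lee–Yang theorem, $\operatorname{Re}\mu_\alpha\ge0$ for $\operatorname{Re}u>0$. The Schwarz–Pick lemma gives $|u\mu_\alpha'|\le\mu_\alpha$ for $u>0$. So $\mu_\alpha(1)$ and $\mu_\alpha(1/L)$ differ by a factor of at most $L$.

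At $u=1/L$ the marks change the weights by a factor of at most $e$. Hence $p_\alpha/(eL)\le\mu_\alpha(1/L)\le e\,p_\alpha$.

At $u=1$ the marked loops have total weight $2^L$, whatever the pairing. Hence $\mu_\alpha(1)$ does not depend on $\alpha$. ∎

Write $G(I)$ for the logarithm of the inverse gap of a subchain $I$.

**Lemma 2.** *Let $I$ have white walls and let $s\ge0$. The following statements hold, also with the colours exchanged.*

*(a) With the top and bottom wired in black, the probability $f(t)$ of a black vertical crossing of height $t$ satisfies*
$$e^{-t\Delta}\le f(t)\le CN^5e^{-t\Delta/2}.$$
*Moreover, $G(I)$ does not decrease when $I$ is enlarged keeping its wall colour. In particular $G\ge0$.*

*(b) If $G(I)\ge s$, then $I\times[0,ke^s]$ has a black vertical crossing with probability at least $N^{-Ck}$, given anything outside $I\times[-e^s,(k+1)e^s]$.*

*(c) Suppose that $I$ consists of $k$ consecutive subchains with $G\le s$, and put $t=e^s\ln^2N$. Then $I\times[0,Ckt]$ has a white horizontal crossing with probability at least $t^{-Ck}$, given anything outside this rectangle widened by one site. Consequently*

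$$G(I)\le Ck(s+\ln N).\tag{1}$$

*Proof.* (a) The vector $S_i^z|0\rangle$ is a triplet. It overlaps the lowest triplet, by the Marshall–Lieb–Mattis sign rule. By (F4), the probability of an interface therefore decays at exactly the rate $\Delta$, for any boundary condition. Monotonicity in $I$ follows from (F1). Since $f$ is submultiplicative, $f(t)\ge e^{-t\Delta}$.

Under $\phi$, the loop through a point at mid-height reaches the top or bottom with probability at most $2Ne^{-t\Delta/2}$. Lemma 1 extends this bound to every boundary condition, at the cost $CN^3$. Summing over the $N$ points at mid-height gives the upper bound.

(b) Apply (a) at height $2e^s$, and then Lemma 1. Even under the least favourable boundary condition, a black path joins some prescribed column at mid-height to some prescribed column at the top or bottom with probability at least $N^{-C}$. Concatenate such paths and their time reflections by FKG.

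(c) First take one piece $[a,b]$ and height $t$. The least favourable measure is that of the chain $[a-1,b+1]$ with top and bottom wired in black. Condition on the links of its two outer bonds. With probability at least $1/2$ there are at most $Ct$ of them.

Cut the lines $a$ and $b$ at these links and at their ends. This produces at most $L=Ct$ loose ends on each side, and the outer lines merely pair them. There is also a trivial pairing, which undoes the cuts and joins the top of each of the two lines to its bottom.

With the trivial pairing on both sides we recover the piece itself. By (a), it has a white crossing with probability at least $c$. In that case the bottom ends of lines $a$ and $b$ lie on the same loop.

Now restore the true pairing on the right. By Lemma 1, the loop through the bottom of line $a$ meets a right loose end with probability at least $cL^{-3}$. It therefore meets a particular one, $x$, with probability at least $cL^{-4}$. Restore the true pairing on the left and apply Lemma 1 to $x$. A loop then joins the two sides with probability at least $cL^{-7}$, and its white side is the required crossing.

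For several pieces, fix the starting and ending times of each crossing to within one unit, at the cost $t^{-2}$. Translate the crossings so that these times match, and join them by FKG and (F2). Finally, $f(Ckt)\le1-t^{-Ck}$, and (a) gives (1). ∎

### 2.3 Mixing in imaginary time

Let $s(r)$ be a median of $G_r$. Call a sample *good at length $r$* if it has the following two properties.

- Every interval of length $r\ln^2N$ contains subchains of both wall colours with $G\ge s(r)$.
- Every subchain of length $\ell$ splits into at most $C(\ell/r+\ln^2N)$ subchains with $G\le s(r)+C$.

A sample is good with probability at least $1-1/N$. The first property follows from independence. For the second, grow a piece two sites at a time until $G>s(r)$, split off its last two sites, and start again. The steps are independent. By Lemma 2(a), each is longer than $r$ with probability at least $1/2$. Chernoff's bound and a union bound complete the argument.

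For the rest of §2, fix an even $r$ with $N^{0.99}\le r\le N$ and a sample that is good at $r$. Put $s=s(r)$ and

$$n=\lceil N/r\rceil+12,\qquad \ln\tau_0=(s+n)\ln^CN,\qquad \ln M=Cn^2\ln^2N.$$

**Lemma 3.** *The following hold for every subchain.*

*(a) For any boundary condition, $P(\mathcal N_{\tau_0}>n)\le e^{-N^2}$.*

*(b) If a boundary condition is imposed at time distance at least $\tau_0$ from a slab, every event in the slab has probability within a factor $M$ of its $\phi$-probability.*

*Proof.* (a) Take white walls. Divide the subchain into blocks of length about $r\ln^2N$. Divide time into layers of height $e^s\ln^CN$, and use every third layer. Say that there are $k$ of these.

Call a layer *cut* if every block has a white vertical crossing in it. By Lemma 2(b), a layer is cut with conditional probability at least $q=\exp(-n\ln^CN)$. Except with probability $e^{-qk/8}$, at least $qk/2$ layers are cut.

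Suppose that there are more than $n$ interfaces $\gamma_1,\gamma_2,\dots$. In a cut layer, each has an arc crossing the layer, and these arcs cannot cross the white paths. So six consecutive interfaces have such arcs within two adjacent blocks. Among them are $\gamma_a$ and $\gamma_{a+3}$ with white inner sides. For some $a$, this happens in at least $qk/(2N)$ layers.

Reveal these two interfaces from the outside. There are at most $N^2$ choices for their ranks from the left and from the right. By Lemma 2(c), each of the layers just found connects them in white with conditional probability at least $p=\exp(-(s+1)\ln^CN)$. But a white connection is impossible, since two other interfaces lie between them.

The probability in question is therefore at most $e^{-qk/8}+N^2(1-p)^{qk/(2N)}$. Take $k=N^4/(pq)$.

(b) Let $Z(\alpha_1,\alpha_2)$ be the partition function of a slab of height $\tau_0$ with pairings $\alpha_1$ and $\alpha_2$. It suffices to show that

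$$\ln Z(\alpha_1,\alpha_2)=g_1(\alpha_1)+g_2(\alpha_2)+O(n^2\ln^2N).\tag{2}$$

Indeed, applying (2) to the buffers below and above the given slab shows that the outer pairings cancel in the normalization.

Let $X=X^++X^-$ flip the occupation of a line. Insert $e^{h_1X}$ on every line at the bottom and $e^{h_2X}$ on every line at the top. Up to constants, these are marks with $u=\tanh h$. Write $e^{hX}$ as the limit of $[(1+aX^+)(1+bX^-)]^k$ with $a=b=h/k$, and give each factor its own variable. The polynomial $1+xy+ax=x(y+a+1/x)$ of a factor has no zeros in the right half-plane. The same is therefore true of the resulting multi-affine polynomial $Z$.

Regard the exponents $\xi_i\in\{0,1\}$ of these variables as random, with law given by the terms of $Z$. Occupation means spin up on odd sites and spin down on even sites. Let $q_i=\pm1$ be the change in $S^z$ made by factor $i$. The pairings carry no spin, so $\sum q_i\xi_i=0$.

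Inverting the variables with $q_i=-1$ thus gives a homogeneous polynomial without zeros in a half-plane. Such a polynomial is real stable, and its exponents are pairwise negatively correlated [14]. Hence $q_iq_j\operatorname{Cov}(\xi_i,\xi_j)\le0$ for $i\ne j$.

The spin carried through the slab is $Q=\sum_{\rm bottom}q_i\xi_i=-\sum_{\rm top}q_j\xi_j$. It follows that

$$\Big|\frac{\partial^2\ln Z}{\partial\ln h_1\,\partial\ln h_2}\Big|\le\sum_{i\in{\rm bottom},\ j\in{\rm top}}|\operatorname{Cov}(\xi_i,\xi_j)|=\operatorname{Var}Q .$$

Now $|Q|\le\mathcal N_{\tau_0}/2$. For $h_1,h_2\le\ln N$, the marks change weights by at most $N^{2N}$. So (a) gives $\operatorname{Var}Q\le n^2$.

Integrate both fields from $1/N$ to $\ln N$. At the lower limit, the marks on a boundary can be removed at bounded cost. At the upper limit, they can be replaced by $u=1$ at bounded cost, and then the pairing on that boundary drops out. This proves (2). ∎

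We shall often use the following consequence, which we call *repetition*. Suppose that an event in a slab of height $t\ge\tau_0$ has probability $p$. Then one of its translates occurs within height $2kt$, except with probability at most $(1-p/M)^k$.

### 2.4 Effective couplings

Let $h_t^\chi(I)$ be the $\phi$-probability that the colour $\chi$ crosses $I\times[0,t]$ horizontally. Let $\nu(t)$ be the least $m$ with $\phi(\mathcal N_t\le m)\ge1/2$. It is nonincreasing, and $\nu(\tau_0)\le n$. Put $\Lambda=M^{C_1}$, where $C_1$ is large compared with the other constants appearing in powers of $M$.

Suppose that $\tau\ge\tau_0$ and $\nu(\tau)=\nu(\Lambda\tau)=m$. Put $\tau'=M^4\tau$ and $T=10\tau'$. Repetition shows that

$$\phi(\mathcal N_T<m)\le M^{-5}.\tag{3}$$

Hence $\mathcal N_\tau=m$ with probability at least $1/3$. There is therefore an event $\Sigma$ of probability at least $1/M$ on which a slab of height $\tau$ has exactly $m$ interfaces, with prescribed horizontal ranges.

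Let $O_1,\dots,O_m$ be these ranges, enlarged by one site on each side within the chain. Let $O_0$ and $O_{m+1}$ be the two end sites. The *region* $A_j$, for $0\le j\le m$, is the smallest interval containing $O_j$ and $O_{j+1}$. It is called white for even $j$ and black for odd $j$. These intervals have three properties.

**(R1)** For $1\le j\le m$, each colour crosses $O_j$ vertically over height $3\tau$ with probability at least $M^{-C}$.

To see this, fix the end columns of a path running alongside the interface, and concatenate the path with its reflections. At an end of the chain, the white path may be the wall.

**(R2)** The region $A_j$ is crossed horizontally by its own colour in time $\tau$ with probability at least $M^{-2}$.

This follows from $\Sigma$ and (F2). By repetition, the other colour $\chi$ crosses $A_j$ vertically over height $\tau'/2$ with probability at most $e^{-N^2}$. So horizontal $\chi$-crossings inside $A_j$ last at most $\tau'$, apart from a negligible event. For $J\subset A_j$, define the rate

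$$K^\chi(J)=h^\chi_{2\tau'}(J)/\tau'.$$

A union bound then gives $h_t^\chi(J)\le CtK^\chi(J)$ for $t\ge\tau'$. We write $K_j=K^\chi(A_j)$.

**(R3)** If $O_j\subset J\subset A_j$, a $\chi$-crossing of $J$ can be extended across $A_{j-1}$ at the cost $M^{-C}$. The same holds on the right, with $O_{j+1}$ and $A_{j+1}$.

Indeed, at the cost $\tau/(2\tau')$ we may require the crossing to pass through $O_j$ from a point of its left side in a prescribed time window $[u,u+\tau]$. By FKG, add $\chi$-crossings of $A_{j-1}$ during $[u-\tau,u]$ and during $[u+\tau,u+2\tau]$. Add also a vertical $\chi$-crossing of $O_j\times[u-\tau,u+2\tau]$. These three paths are connected, and the original crossing must meet one of them.

**Lemma 4.** *For $0<j<m$, we have $\nu(t)<m$ whenever $t\ge M^C/K_j$.*

*Proof.* In the middle of a slab of height $T$, use (R3) to extend a $\chi$-crossing of $A_j$ on both sides. The resulting event has probability at least $M^{-C}\tau'K_j$. Of the two added crossings on each side, choose one, in such a way that the two chosen time windows are at least $\tau$ apart.

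By Lemma 3(b), $\Sigma$ occurs in both of these windows with probability at least $M^{-3}$. By (3), with probability at least $M^{-3}/2$ we have in addition $\mathcal N_T=m$. Each long interface then contains the corresponding short one in each window.

Reveal the first $j-1$ long interfaces from the left and the last $m-j-1$ from the right, using a wall if there are none. With probability at least $M^{-3}/2$, the innermost two cross the chosen windows inside $O_{j-1}$ and $O_{j+2}$ respectively. Their inner sides have colour $\chi$.

By (F1) and Lemma 3(b), the extended crossing then has conditional probability at least $M^{-C}\tau'K_j$. It connects the two curves, so that $\mathcal N_T=m-2$. Repetition proves the lemma. ∎

Put $t_*=1/\max_{0<j<m}K_j$, with $t_*=\infty$ if $m=0$. By Lemma 4,

$$\nu(t)=m\quad\Longrightarrow\quad t_*\ge M^{-C}t.\tag{4}$$

In particular, $t_*$ exceeds $\tau'$ by a large power of $M$.

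Define $\zeta^\chi_t(J)=\ln_+\big(1/(tK^\chi(J))\big)$, with value 0 for the empty interval. All times used below are less than $\exp(N^{3/2})$.

**Lemma 5.** *For $t\ge\Lambda\tau$, every interval $I$ and either colour $\chi$,*

$$-\ln h_t^\chi(I)=\sum_{j:\ A_j\text{ not of colour }\chi}\zeta_t^\chi(I\cap A_j)+O\big(n\ln M+n\ln_+(t/t_*)\big).\tag{5}$$

*Proof.* Choose a minimal consecutive family of regions covering $I$. For a region outside this family, $I\cap A_j$ lies in a $\chi$-region, and its term vanishes by (R2). Within the family, the interior regions and all overlaps $O_j$ between consecutive members lie in $I$. Write $J_j=I\cap A_j$.

*Lower bound on $h_t^\chi$.* By monotonicity in $t$, it suffices to take $t\le ct_*$. Consider a region $A_j$ of the family that is not of colour $\chi$. By (R3) and repetition, $J_j$ and its neighbours in the family are crossed together with probability at least $M^{-C}\min(1,tK^\chi(J_j))$.

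Each interior $\chi$-region has a vertical $\chi$-crossing of height $t$ with probability at least $1-Ct/t_*\ge1/2$. These vertical crossings join the horizontal ones, and FKG gives the bound. If the family is a single $\chi$-region, use (R2).

*Upper bound on $h_t^\chi$.* Keep only the pieces with $tK^\chi(J_j)<1$. By (R2), apart from a negligible event, a crossing of $I$ crosses each of them within one of $Ct/\tau'$ slabs of height $2\tau'$. It suffices to show that, for any choice of these slabs, the joint probability is at most $\prod_jM^C\tau'K^\chi(J_j)$.

Group the slabs into clusters of height at most $Cn\tau'$ that are separated by at least $\tau_0$. By Lemma 3(b), we may treat each cluster separately. We may also use the measure $\psi$ of a surrounding slab of height $Cn\tau'$, with top and bottom wired in $\chi$.

Let $A$ be a $\chi$-region between two of the pieces. For a slab $S$, let $F(S)$ be the event that the pieces on the left of $A$ are crossed in $S$. Let $F'(S)$ be the corresponding event on the right. Let $S^+$ be $S$ extended by $\tau'$ in both directions. We claim that

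$$\psi(F(S)\cap F'(S))\le C\,\psi(F(S^+))\,\psi(F'(S^+)).\tag{6}$$

Iterating (6), and applying Lemma 3(b) and (R2) to each single piece, gives the required bound.

To prove (6), we adapt the argument of van den Berg, Häggström and Kahn [15]. Let $V$ be the event that $A$ has a vertical $\chi$-crossing of the whole slab. Since $n\tau'\ll t_*$, we have $\psi(V)\ge1/2$.

On $V$, obtain $\omega^L$ from the configuration by painting everything to the right of the leftmost such crossing in colour $\chi$. Define $\omega^R$ symmetrically. Order configurations by their amount of $\chi$.

Given $\omega^L$, the configuration $\omega^R$ is an increasing function of an FKG configuration, wired along the leftmost crossing. Increasing $\omega^L$ moves that boundary to the left, so the law of $\omega^R$ decreases. The same holds with $L$ and $R$ exchanged.

Alternately resampling $\omega^R$ and $\omega^L$ therefore preserves positive association. After discretizing time, this Markov chain is finite, irreducible and aperiodic. So $\omega^L$ is positively associated under $\psi(\cdot\mid V)$, and increasing events of $\omega^L$ and of $\omega^R$ are negatively correlated.

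Let $\tilde F$ be the event that $\omega^L\in F(S)$, and let $\tilde F'$ be the event that $\omega^R\in F'(S)$. Then

$$\psi(F\cap F')\,\psi(V)\le\psi(\tilde F\cap\tilde F'\cap V)\le\frac{\psi(\tilde F\cap V)\,\psi(\tilde F'\cap V)}{\psi(V)}.$$

On $\tilde F\cap V$, each piece on the left is either crossed, or has a path from its left end to the leftmost vertical crossing. Add horizontal $\chi$-crossings of $A$ just below and just above $S$. This costs a bounded factor by FKG and (R2), and it produces $F(S^+)$. The same applies to $F'$, which proves (6). ∎

### 2.5 Formula for the gap

Define

$$Y_t(I)=\ln h_t^{\rm black}(I)-\ln h_t^{\rm white}(I),\qquad R_t=\max_IY_t(I),$$

where a one-site interval has $Y_t=0$. Put $\tau_k=\tau_0\Lambda^k$, $\beta=\tau_{n+1}$ and $E=n^3\ln M$.

**Proposition 1.** *For the chain under consideration,*

$$G=R_\beta+O(\ln\beta+E).\tag{7}$$

*Let $a\le a'<b'\le b$. Suppose that each colour crosses $[a',b']\times[0,\beta]$ vertically with probability greater than $e^{-N^2}$. Then*

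$$Y_\beta([a,b])+Y_\beta([a',b'])=Y_\beta([a,b'])+Y_\beta([a',b])+O(E).\tag{8}$$

*Proof.* Call $k$ stable if $\nu(\tau_k)=\nu(\tau_{k+1})$. At most $n/2$ indices are unstable.

For each maximal run of stable indices, construct the regions at its first index $k$. By (4), formula (5) holds with error $O(n^2\ln M)$ from $\tau_{k+1}$ up to $\tau_{k'+1}$, where $k'$ is the first index of the next run. For the last run there is no upper limit. These ranges, at most $n$ in number, cover all times from $\beta$ on.

In particular, (5) holds at $t=\beta$. Under the hypothesis of (8), no region contains $[a',b']$, by (R2). Each region therefore lies to the right of $a'$ or to the left of $b'$. Its contributions to the two sides of (8) are then identical, which proves (8).

Next consider a range with $m>0$. Formula (5) gives

$$R_t=\max_{i\le j\ {\rm odd}}\ \sum_{l=i}^{j}(-1)^{l+1}\ln\frac1{tK_l}+O(n^2\ln M).$$

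For the lower bound, take $I=A_i\cup\dots\cup A_j$. For the upper bound, take the minimal cover of $I$, enlarge its partial black regions to whole ones, and discard its white end regions.

Every sum in this maximum has one more positive term than negative terms. Hence $R_t+\ln t$ is constant throughout the range, up to $O(n^2\ln M)$.

Let $\tau_e$ be the first of the scales with $\nu(\tau_e)=0$. The whole chain is then crossed by white with probability at least $1/2$. So $0\le R_t\le\ln2$ for $t\ge\tau_e$. By repetition and Lemma 2(a), $G\le\ln\tau_e+O(\ln M)$. If $\beta>\tau_e$, this already gives (7).

Otherwise $\nu(\tau_{e-1})>0$, and Lemma 2(a) gives $G\ge\ln\tau_e-O(\ln M)$. Summing the errors over the ranges yields $R_\beta+\ln\beta=\ln\tau_e+O(E)$, which again gives (7). ∎

## 3. Application to the Random Spin-1/2 Antiferromagnetic Chain

We now use the independence of the couplings. Lengths are rounded to even integers where necessary.

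**Proposition 2.** *Fix $0<\kappa\le1/100$ and $0<\eta\le\kappa/40$, and put*

$$B_N=N^{7\eta}\big(s(N^{1-\kappa})+N^{6\kappa}\big).$$

*For large $N$ there is $a_N\ge0$, with $a_N\sqrt N\le CN^{\kappa/2}B_N$, which has the following property. Each $G_{N'}$ with $N'\le N$ can be coupled with $D$ so that, with probability $1-O(N^{-\eta})$,*

$$G_{N'}=a_N\sqrt{N'}\,\big(D+O(N^{-\eta})\big)+O(B_N).\tag{9}$$

*Proof.* Put $B=N^{-3\eta}B_N$.

*Choice of scale.* Let $r_i=N^{1-\kappa+i\eta}$, and let $\beta_i$ be the time $\beta$ of §2 for $r=r_i$. Then

$$\ln\beta_i\le(s(r_i)+N^{4\kappa})\ln^CN.$$

Take the first $i$ for which either $r_i\ge N^{1-2\eta}$ or $s(r_{i+1})\ge\ln(3\beta_i)$. The number of steps is bounded, so

$$s(r_i)\le N^{o(1)}\big(s(r_0)+N^{4\kappa}\big).$$

If $r_i\ge N^{1-2\eta}$, then (1) gives $G_{N'}\le B$ in a good sample, and we take $a_N=0$.

Otherwise apply §2 with $r=r_i$, in a sample that is good at both $r_i$ and $r_{i+1}$. Choose an odd $\ell$ close to $2r_{i+1}\ln^2N$, and divide the chain into blocks at the points $x_j=j\ell$. The interior of every block contains subchains of both wall colours with $G\ge\ln3\beta$.

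By Lemmas 2(a) and 3(b), each block satisfies the hypothesis of (8). By Lemma 2(c), $|Y_\beta(I)|\le B$ for every interval of length at most $10\ell$. We also have $\ln\beta+NE/\ell\le B$.

Telescoping (8) and using (7), we obtain

$$G_{N'}=\max_{j_1\le j_2}\sum_{j=j_1}^{j_2}\Big(Y_\beta([x_{j-1},x_{j+1}])-Y_\beta([x_{j-1},x_j])\Big)+O(B).\tag{10}$$

Here the maximum may be restricted to indices a few blocks away from the ends.

*Locality.* Let $U_j=(x_{j-2},x_{j+2}]$. Removing the two end sites of $U_j$ reverses its wall colour. By (F1), each crossing probability in the $j$th term of (10) lies between its values for these two subchains.

These two values differ by at most $M^C$. To see this for a $\chi$-crossing, wire the top and bottom in $\chi$ at distance $\tau_0$ from the slab, which costs a factor $M$. Even with unfavourable walls, both outer blocks then have vertical $\chi$-crossings with probability at least $c$, by Lemma 2(a). Given the outermost such crossings, the measure between them dominates, up to a bounded factor, the one with favourable walls.

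We may therefore compute the $j$th term in the isolated chain $U_j$, with error $O(\ln M)$. Call the result $y_j$, and set it to zero if $|y_j|>2B$. This truncation has no effect in a good sample.

Since $\ell$ is odd, a shift by one block exchanges the colours. Hence $y_j$ is $(-1)^j$ times a fixed function of the couplings in $U_j$. The variables $z_j=y_{2j}+y_{2j+1}$ are thus stationary, have mean zero and are bounded by $4B$. Each depends on a bounded number of consecutive independent blocks.

*Brownian approximation.* Gordin's decomposition gives $z_j=d_j+g_j-g_{j+1}$. Here the $d_j$ are stationary, finitely dependent martingale differences, and $|d_j|,|g_j|\le CB$. Put $v=\mathbb E\,d_j^2$ and $a_N^2=v/(2\ell)$. The stated bound on $a_N$ follows from $\ell\ge N^{1-\kappa}$.

The Skorokhod embedding [16, Theorem A.1] represents the partial sums of the $d_j$ as $W(T_j)$. The increments of $T_j$ have the same conditional means as $d_j^2$, and second moments at most $C\,\mathbb E\,d_j^4\le CvB^2$. Doob's inequality and finite dependence give

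$$\mathbb E\max_{j\le k}|T_j-jv|^2\le CkvB^2 .$$

Take $k=\lfloor N'/(2\ell)\rfloor$. Outside probability $O(N^{-\eta})$, all these time errors are at most $N^\eta B\sqrt{kv}$. By the modulus of continuity of $W$, the maximum in (10) then equals

$$a_N\sqrt{N'}\,D+O\Big(N^\eta\big[(Ba_N\sqrt{N'})^{1/2}+B\big]\Big).$$

The inequality $N^\eta\sqrt{Bx}\le N^{-\eta}x+N^{3\eta}B$ gives (9). ∎

**Proof of the Theorem.** Let $d$ be the median of $D$, near which $D$ has a positive continuous density. Taking medians in (9) gives

$$s(N')=d\,a_N\sqrt{N'}\,\big(1+O(N^{-\eta})\big)+O(B_N),\qquad N'\le N.\tag{11}$$

Define

$$\theta=\limsup_{N\to\infty}\frac{\ln(1+s(N))}{\ln N}.$$

By (F2) and Lemma 2(a), $\theta\le1$. From (11) and the bound on $a_N$,

$$\theta\le\kappa/2+7\eta+\max\big((1-\kappa)\theta,\ 6\kappa\big).$$

Letting $\eta\to0$ gives $\theta\le1/2$.

Now fix $\kappa=1/100$ and $\eta=\kappa/40$. Then $B_N=O(N^{1/2-\eta})$. Put $\sigma_N=s(N)/(d\sqrt N)$. By (11),

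$$|\sigma_{N'}-\sigma_N|\le CN^{-\eta}(1+\sigma_N)\qquad\text{for }N/2\le N'\le N.$$

These errors are summable over dyadic scales. Hence $\sigma_N=\sigma+O(N^{-\eta})$ for some finite $\sigma$, and $a_N\to\sigma$. Equation (9) with $N'=N$ proves the limit law.

Finally, let $\sigma=0$. The rate just obtained gives $\theta<1/2$. Suppose that $\theta>0$. Choose $\kappa\ll\theta$ and $\eta\ll\kappa\theta$. Take a sequence of lengths $N'$ with $s(N')=(N')^{\theta+o(1)}$, and put $N=(N')^{1+\kappa/2}$.

Then $B_N=o(s(N'))$. Applying (11) at $N'$ and at $N$ gives

$$s(N)\ge c\,s(N')\sqrt{N/N'}=N^{\frac{\theta+\kappa/4}{1+\kappa/2}+o(1)}.$$

Since $\theta<1/2$, this exponent exceeds $\theta$, a contradiction. So $\theta=0$. In a sample that is good at length $N$, (1) gives $G_N\le C(s(N)+\ln N)\ln^2N=N^{o(1)}$. ∎

## 4. Summary and Discussion

We have proved that $\ln(1/\Delta)/\sqrt N$ has the limit law $\sigma D$ for every distribution of couplings bounded away from zero and infinity. No strong disorder or weak interaction is assumed. The bound $\ln(1/\Delta)=O(\sqrt N)$ is unconditional, and no tunnelling exponent other than $0$ or $1/2$ is possible.

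This reduces the universality question raised in [3] to a single number. For the binary distribution, the proportion of the two couplings enters the limit only through $\sigma$. When $\sigma>0$, the scaling function is given by

$$P(D>x)=4\sum_{k\ge0}(-1)^k\big[1-\Phi((2k+1)x)\big],$$

where $\Phi$ is the standard normal distribution function. Its tail is Gaussian, as observed numerically in [3].

Hida's algorithm produces the gaps of overlapping subchains as a by-product. Lemma 2 shows that these data control the gap of the full chain. The full gap is at most that of any subchain with the same wall colour, and (1) bounds it from below in terms of the gaps of the pieces.

The remaining problem is to prove $\sigma>0$ for nonconstant couplings, as the perturbative argument [6] and the numerical results [3,8] indicate. By the theorem, it is enough to show that the median of $\ln(1/\Delta)$ exceeds $N^\varepsilon$ for some $\varepsilon>0$ and infinitely many $N$.
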